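\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\renewcommand{\thelemma}{\Alph{lemma}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\E}{\mathsf E}
\newcommand{\G}{\mathcal G}
\newcommand{\law}{\operatorname{law}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\eps}{\varepsilon}

\title{Absence of hidden phase transitions: an almost sure condition for factors of $g$-measures, and long-range spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Verbitskiy conjectured that a $1$-block factor of a $g$-measure with square summable variations is again a $g$-measure. Johansson, \"Oberg and Pollicott gave a counterexample. We prove that the conjecture is true almost surely, and under a weaker hypothesis: if $\limsup\sqrt n\,\var_n\log g<1/50$, then almost every fibre of every $1$-block factor carries exactly one Gibbs measure, and the induced $g$-function is continuous almost everywhere. A counterexample shows that this rate is optimal up to a logarithmic factor. For continuity everywhere, we show that Berbee's condition is exactly optimal. The method also shows that the one-dimensional Ising spin glass with couplings $\omega_{ij}|i-j|^{-\alpha}$ almost surely has a unique Gibbs measure, at each positive temperature, in the whole range $\alpha>1$. Boundary conditions may depend on the disorder; in this strong sense uniqueness was known for $\alpha>3/2$.
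\end{abstract}

{\small\tableofcontents}

\section{Introduction}

A stationary process on a finite alphabet whose transition probabilities depend continuously on the whole past is called a chain with complete connections or, following Keane \cite{keane}, a $g$-measure. To fix notation, let $A$ be finite, let $X=A^{\ZZ_+}$, and let $T$ be the left shift. A \emph{$g$-function} is a continuous, strictly positive function $g$ on $X$ with $\sum_{a\in A}g(ax)=1$ for all $x$. An invariant probability measure $\mu$ is a \emph{$g$-measure} if $\mu(x_0\mid Tx)=g(x)$. Regularity is measured by the nonincreasing sequence
\[
r_n=\var_n\log g=\sup\{|\log g(x)-\log g(x')| : x_i=x'_i\text{ for }i<n\}.
\]

The $g$-measure is unique under Berbee's condition \cite{berbee}
\begin{equation}\label{berbee}
\sum_{n\ge1}e^{-r_1-\dots-r_n}=\infty,
\end{equation}
and also when $\sum r_n^2<\infty$ \cite{JO}. The second condition was relaxed to $r_n=o(n^{-1/2})$ in \cite{JOP12}, and to $\limsup\sqrt n\,r_n<2$ in \cite{BCJO}. Uniqueness can fail \cite{BK}, and it can do so with $(r_n)\in\ell^p$ for any given $p>2$ \cite{BHS}.

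Now merge some symbols by a map $\pi:A\to\tilde A$, applied at each site. The image $\tilde\mu=\mu\circ\pi^{-1}$ is a \emph{$1$-block factor} of $\mu$, and $\tilde g(y)=\tilde\mu(y_0\mid Ty)$ is its induced $g$-function. When does $\tilde g$ have a continuous version? It does if the variations are summable \cite{verb}; see \cite{CU,KP,RW,piraino} for related results. Verbitskiy \cite{verb} conjectured that square summability is enough. Johansson, \"Oberg and Pollicott \cite{JOP} proved that \eqref{berbee} is enough, but they disproved the conjecture by an example with $r_n=O(1/n)$. In their example one fibre $\pi^{-1}y$ contains a long-range Ising model at low temperature. This is a hidden phase transition in the sense of van Enter, Fern\'andez and Sokal \cite{EFS}.

That fibre lies over a very atypical point. It says nothing about the pasts that an observer actually sees, and as far as we know nothing has been proved about continuity at such pasts in the range $1/n\ll r_n\lesssim n^{-1/2}$. By analogy with almost Gibbsian measures \cite{MRV}, we call $\tilde\mu$ an \emph{almost $g$-measure} if some version of $\tilde g$ is continuous at $\tilde\mu$-almost every point. Our results are the following.

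{\bf Theorem \ref{main}} and {\bf Corollary \ref{cor}} show that if
\begin{equation}\label{cond}
\limsup_{n\to\infty}\sqrt n\,r_n<\tfrac1{50},
\end{equation}
then almost no fibre has a phase transition, and every $1$-block factor is an almost $g$-measure. Square summability implies \eqref{cond}, since $r_n$ is monotone. So Verbitskiy's conjecture fails only on a null set. Up to the constant, \eqref{cond} is also the condition of \cite{BCJO} for uniqueness of $\mu$ itself.

{\bf Theorem \ref{counter}} gives a unique $g$-measure with $r_n=O((\log n)^3/\sqrt n)$ and a factor that is not an almost $g$-measure. In particular, square summability cannot be replaced by $p$-summability for any $p>2$. We have not optimised the constant in \eqref{cond}, and we do not close the logarithmic gap.

{\bf Theorem \ref{exact}} shows that for continuity everywhere, \eqref{berbee} is the exact condition on the variations. In \cite{JOP} it was shown to be optimal up to a constant factor.

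The difficulty in Theorem \ref{main} is that continuity at $y$ concerns all remote boundary conditions, including those chosen with full knowledge of $y$. Such a boundary condition can change the energy in $[0,n)$ by $r_1+\dots+r_n$, which may be of order $\sqrt n$. The martingale cancellation behind \cite{JO} is not available for it. Nor does it fall under the conditional ergodic theory of nonlinear filtering \cite{vH,TvH}, where initial conditions are fixed before the observations are made.

The same difficulty is familiar for the one-dimensional spin glass with couplings $\omega_{ij}|i-j|^{-\alpha}$. Khanin \cite{khanin} proved that its Gibbs measure is unique for $\alpha>3/2$. For $\alpha>1$, Campanino, Olivieri and van Enter \cite{COE} proved uniqueness only for boundary conditions that do not depend on the disorder; see \cite{vE} for this distinction. For $1/2<\alpha\le1$, boundary conditions that depend on the disorder produce uncountably many Gibbs measures at every temperature \cite{GNS}. To our knowledge the range $1<\alpha\le3/2$ has remained open. {\bf Theorem \ref{glass}} proves uniqueness there.

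Both positive results rest on one observation. A configuration that carries information $u$ about the environment can extract a boundary energy of order at most $\sqrt u$. On the other hand, for a Gibbs measure the information inside a box is bounded by the boundary energy of that box. Iterating over scales shows that both are bounded. Under \eqref{cond} this is not quite enough, since even an uninformed boundary costs $\log n$. We recover the logarithm from the entropy of the position of an interface, by a gluing lemma that holds for any two Gibbs measures on a fibre.

Several ingredients are classical. Uniqueness through bounded relative entropy goes back to \cite{araki,BLP}, and the balance between the energy and the entropy of an interface to \cite{thouless,SS}. The square root bound is a form of the entropy inequality, used in a similar way in \cite{RZ}. The counterexample uses a hierarchy of majority votes, as do \cite{BK,BHS}.

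\section{Gibbs measures, $g$-measures and the long-range spin glass}

\subsection{Relative entropy}

We write $D(\nu\|\mu)$ for relative entropy, and $D_n(\nu\|\mu)$ for the relative entropy of the first $n$ coordinates. It is jointly convex and decreases under measurable maps. Also $D_n\uparrow D$, and $D(\nu\|\mu)<\infty$ implies $\nu\ll\mu$. For $f$ bounded below we have the entropy inequality
\begin{equation}\label{DV}
\int f\,d\nu\le D(\nu\|\mu)+\log\int e^f\,d\mu .
\end{equation}
Throughout, $C$ denotes a constant that may change from line to line but does not depend on the scale.

The iteration over scales is contained in the following lemma.

\begin{lemma}\label{rec}
Let $0<\theta<1$. Suppose that for all $p\ge1$ we have $0\le u_p\le C3^{\theta p}$ and
\[
u_p\le\tfrac14u_{p+1}+C\sum_{k\ge0}3^{-k/2}\sqrt{1+u_{p+k+1}}.
\]
Then $\sup_pu_p<\infty$.
\end{lemma}

\begin{proof}
For $\eps>0$ let $S=\sup_p(1+u_p)/(1+\eps3^{\theta p})$, which is finite. Then $1+u_{p+j}\le S3^{\theta j}(1+\eps3^{\theta p})$. Inserting this in the hypothesis gives $S\le1+\frac34S+C'\sqrt S$, where $C'$ does not depend on $\eps$. So $S$ is bounded uniformly in $\eps$. Let $\eps\to0$.
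\end{proof}

\subsection{Gibbs measures on fibres}

For $a\in A^t$ and $\xi\in X$, put
\[
g_t(a\mid\xi)=\prod_{j=0}^{t-1}g(T^j(a\xi)).
\]
Under a $g$-measure, this is the law of $x_{[0,t)}$ given $T^tx=\xi$. A \emph{symbolic map} is a product $\pi=\pi_0\times\pi_1\times\cdots:X\to Y$ of maps from $A$ onto finite sets. It is \emph{homogeneous} if the $\pi_i$ are all equal. Define
\[
\tilde g_t(\tilde a\mid\xi)=\sum_{a:\,\pi a=\tilde a}g_t(a\mid\xi),\qquad
\gamma_t(a\mid\xi)=\frac{g_t(a\mid\xi)}{\tilde g_t(\pi a\mid\xi)}.
\]
For all $a,\xi,\xi'$,
\begin{equation}\label{crude}
\gamma_t(a\mid\xi)\le e^{2(r_1+\dots+r_t)}\gamma_t(a\mid\xi').
\end{equation}

For $y\in Y$, let $\G_y$ be the set of probability measures $G$ on $\pi^{-1}y$ such that
\[
G(x_{[0,t)}=a\mid T^tx)=\gamma_t(a\mid T^tx)\qquad\text{whenever }\pi a=y_{[0,t)}.
\]
These are the Gibbs measures on the fibre. The kernels $\gamma_t$ are consistent and continuous. Hence each $\G_y$ is nonempty, and $\{(y,G):G\in\G_y\}$ is compact in the weak topology. Let $\mu=\int\mu_y\,d\tilde\mu(y)$ be the disintegration of a $g$-measure. Then $\mu_y\in\G_y$ for almost every $y$, since conditioning on $(y,T^tx)$ is the same as conditioning on $(y_{[0,t)},T^tx)$.

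We use three standard facts about the Gibbs measures of a specification \cite[Chapter 7]{georgii}.
\begin{itemize}
\item[(G1)] A Gibbs measure conditioned on a tail event of positive measure is a Gibbs measure.
\item[(G2)] If $G$ and $G'$ are Gibbs measures, $G$ is tail trivial and $G'\ll G$, then $G'=G$.
\item[(G3)] If there are several Gibbs measures, then there are two mutually singular ones.
\end{itemize}
We also use the Jankov--von Neumann theorem \cite[Theorem 18.1]{kechris}: from the nonempty sections of a Borel subset of a product of standard Borel spaces, points can be chosen in a universally measurable way.

\subsection{The long-range spin glass}

Let $S=\ZZ$ or $S=\ZZ_+$, and let $\alpha>1$. To each unordered pair $ij$ of distinct sites attach the coupling $J_{ij}=\omega_{ij}|i-j|^{-\alpha}$. The $\omega_{ij}$ are independent and satisfy
\[
\E e^{\lambda\omega_{ij}}\le e^{\lambda^2/2}\qquad\text{for all real }\lambda.
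\]
Standard Gaussians and fair signs are examples. Almost surely $\sum_j|J_{ij}|<\infty$ for all $i$. A Gibbs measure at inverse temperature $\beta$ is a probability measure on $\{-1,1\}^S$ whose conditional law on each finite set $\Lambda$, given the spins outside, is proportional to
\[
\exp\Big(\beta\sum_{\{i,j\}\cap\Lambda\ne\emptyset}J_{ij}\sigma_i\sigma_j\Big).
\]

\begin{theorem}\label{glass}
Let $\alpha>1$ and $0\le\beta<\infty$. For almost every $J$ there is exactly one Gibbs measure.
\end{theorem}

We prove this in Section 4. By \cite{GNS}, the range of $\alpha$ cannot be enlarged.

\section{An almost sure condition for factors of $g$-measures}

\subsection{Gluing two Gibbs measures}

Fix $m=3^p$. Form a binary tree of intervals of integers. The root is $[m,2m)$, and the children of an interval with more than one point are its first and last thirds. Let $d=d(v)$ be the depth of the node $v$. If $d<p$, the \emph{gap} $\Gamma_v$ is the middle third of $v$. For a leaf $v=\{t\}$, the gap is the empty interval $[t,t)$. Writing $\Gamma_v=[t_v,t_v+\ell_v)$, we have
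\begin{equation}\label{gap}
m\le t_v\le t_v+\ell_v\le2m,\qquad \ell_v+1\ge3^{p-d-1}.
\end{equation}
Fix a point $x^*\in X$. With $t=t_v$, define
\[
F_v(x)=\log\frac{\gamma_t(x_{[0,t)}\mid T^tx)}{\gamma_t(x_{[0,t)}\mid x_{\Gamma_v}x^*)}.
\]
This continuous function measures the interaction across the gap.

\begin{lemma}\label{glue}
Let $G,G'\in\G_y$. There is a random triple $(v,x,z)$, whose law depends measurably on $(G,G')$, such that $x$ has law $G$, $z_{[0,m)}=x_{[0,m)}$, and
\[
D(\law z\,\|\,G')\le\E\big[F_v(x)-F_v(z)-d\log2+4\log(d+2)\big].
\]
\end{lemma}

\begin{proof}
We attach to each node two measures $R_v\le G$ and $R'_v\le G'$ of equal mass, starting with $G$ and $G'$ at the root. For a word $b$ on $\Gamma_v$, write $R_v[b]$ for the mass of $\{x_{\Gamma_v}=b\}$, and put
\[
h_v(b)=\min(R_v[b],R'_v[b]).
\]
Let $O_v$ be obtained from $R_v$ by multiplying by $h_v(b)/R_v[b]$ on each set $\{x_{\Gamma_v}=b\}$. Define $O'_v$ from $R'_v$ in the same way. Both children of $v$ receive the measures $R_v-O_v$ and $R'_v-O'_v$. At a leaf the gap is empty, so $O_v=R_v$. Therefore $\sum_v2^{-d(v)}O_v=G$.

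Choose $(v,b)$ with probability $2^{-d}h_v(b)$. Then choose $x$ and $x'$ independently from $O_v$ and $O'_v$, each conditioned to equal $b$ on $\Gamma_v$. Thus $x$ has law $G$. With $t=t_v$, put
\[
a=x_{[0,t)},\qquad\xi=T^tx,\qquad\xi'=T^tx',\qquad z=a\xi'.
\]

We claim that $z$ and $d$ determine $v$. For a node $u$ that is not a leaf, let $S_u=\{b:R_u[b]>R'_u[b]\}$. The measure $R_u-O_u$ is carried by $\{x_{\Gamma_u}\in S_u\}$, and $R'_u-O'_u$ is carried by the complement. Suppose that $u$ is a strict ancestor of $v$. If $v$ lies in the last third of $u$, then $z_{\Gamma_u}=x_{\Gamma_u}\in S_u$. If $v$ lies in the first third, then $z_{\Gamma_u}=x'_{\Gamma_u}\notin S_u$. So every $z$ defines a path $v_0(z),\dots,v_p(z)$ from the root, and almost surely $v=v_d(z)$.

Let $P$ be the law of $(v,a,\xi,\xi')$, and write $G_t=G\circ T^{-t}$ and $G'_t=G'\circ T^{-t}$. It is carried by the set where $v=v_d(z)$ and $\xi,\xi'$ begin with a common word $b$ of length $\ell_v$. Since $O_v\le G$ and $O'_v\le G'$, on this set
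\[
P\le\frac{2^{-d}}{h_v(b)}\,\gamma_t(a\mid\xi)\,G_t(d\xi)\,G'_t(d\xi').
\]

Define a second law $Q$ as follows. Sample $z=a\xi'$ from $G'$. Independently, sample $d\ge0$ with probability $q_d=1/((d+1)(d+2))$. If $d\le p$, set $v=v_d(z)$ and $b=z_{\Gamma_v}$, and sample $\xi$ from $G_t$ conditioned to begin with $b$. If $d>p$, give $v$ and $\xi$ a dummy value. On the same set,
\[
Q=\frac{q_d}{G[b]}\,\gamma_t(a\mid\xi')\,G_t(d\xi)\,G'_t(d\xi').
\]
The law of $z$ under $Q$ is $G'$. Hence
\[
D(\law z\,\|\,G')\le D(P\|Q)\le
\E\Big[\log\frac{\gamma_t(a\mid\xi)}{\gamma_t(a\mid\xi')}-d\log2+2\log\frac1{q_d}+\log\frac{q_dG[b]}{h_v(b)}\Big].
\]
The first term equals $F_v(x)-F_v(z)$, because $x$ and $z$ agree on $[0,t+\ell_v)$. By Jensen's inequality, the expectation of the last term is at most $\log\sum_v2^{-d(v)}q_{d(v)}\le0$.
\end{proof}

\subsection{The cost of changing a boundary condition}

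\begin{lemma}\label{mom}
Suppose that $\xi,\eta,\eta'\in X$ agree in their first $\ell$ coordinates, and let $V=\sum_{i=\ell+1}^{\ell+t}r_i^2$. If $a$ has law $g_t(\cdot\mid\xi)$, then for $\lambda\ge1$,
\[
\E\exp\Big(\lambda\Big|\log\frac{\gamma_t(a\mid\eta)}{\gamma_t(a\mid\eta')}\Big|\Big)\le2e^{16\lambda^2V}.
\]
\end{lemma}

\begin{proof}
Let $L_\eta=\log\big(g_t(a\mid\eta)/g_t(a\mid\xi)\big)$. Reveal the symbols in the order $a_{t-1},\dots,a_0$. The $i$th step adds to $L_\eta$ a term $Z$ with $|Z|\le r:=r_{\ell+i}$. Conditionally on the earlier steps, $\E e^Z=1$. Jensen's inequality and Hoeffding's lemma give $-r^2/2\le\E Z\le0$, and then $\E e^{sZ}\le e^{s^2r^2}$ for $|s|\ge1$. Thus $\E e^{sL_\eta}\le e^{s^2V}$ for $|s|\ge1$.

Define $\tilde L_\eta$ in the same way from $\tilde g_t$. Since $e^{\tilde L_\eta}=\E[e^{L_\eta}\mid\pi a]$, it obeys the same bound by Jensen's inequality. The logarithm in the statement equals $L_\eta-\tilde L_\eta-L_{\eta'}+\tilde L_{\eta'}$. Apply H\"older's inequality with four factors, once for each sign.
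\end{proof}

We shall apply this bound to a configuration that does not have law $\mu$, at a node that depends on the configuration. Suppose that the bounded functions $f_v$ depend on the first $n\le\infty$ coordinates and satisfy $\int e^{\lambda|f_v|}d\mu\le2e^{16\lambda^2V_v}$. Then for every random pair $(v,x)$,
\begin{equation}\label{select}
\E|f_v(x)|\le\frac{D_n(\law x\,\|\,\mu)+(2\,\E d+2)\log2}{\lambda}+16\lambda\,\E V_v .
\end{equation}
Indeed, the function $\sum_u2^{-2d(u)-2}e^{\lambda|f_u|-16\lambda^2V_u}$ has $\mu$-integral at most $1$. Apply \eqref{DV} to its logarithm, and keep only the term $u=v$.

\subsection{One-block factors and almost sure continuity}

\begin{theorem}\label{main}
Suppose that $g$ satisfies \eqref{cond}. Let $\mu$ be a $g$-measure and let $\pi:X\to Y$ be any symbolic map.
\begin{itemize}
\item[(i)] For $\tilde\mu$-almost every $y$, we have $\G_y=\{\mu_y\}$.
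\item[(ii)] The map $y\mapsto\mu_y$ has a version that is weakly continuous at $\tilde\mu$-almost every point.
\end{itemize}
\end{theorem}

\begin{proof}
The main step is the following claim.

\medskip
\noindent\emph{Claim. Let $G_y,G'_y\in\G_y$ depend measurably on $y$. Suppose that $G'_y\le N\mu_y$ almost everywhere, for some constant $N$. Then $G_y\ll G'_y$ almost everywhere.}
\medskip

Put
\[
u_p=\int D_{3^p}(G_y\|G'_y)\,d\tilde\mu(y).
\]
It is enough to show that $(u_p)$ is bounded. On the first $t$ coordinates, both $G_y$ and $G'_y$ are mixtures of the kernels $\gamma_t(\cdot\mid\xi)$. So \eqref{cond} and \eqref{crude} give $u_p\le C3^{p/2}$.

Fix $m=3^p$. Sample $y$ from $\tilde\mu$, and then $(v,x,z)$ as in Lemma \ref{glue}. Put
\[
K=\int D(\law(z\mid y)\,\|\,G'_y)\,d\tilde\mu(y),\qquad\bar d=\E d.
\]
By the lemma, $K$ is finite and
\begin{equation}\label{K}
u_p\le K\le\E|F_v(x)|+\E|F_v(z)|-\bar d\log2+4\log(\bar d+2).
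\end{equation}
Since $G'_y\le N\mu_y$, convexity gives
\begin{equation}\label{info}
D(\law z\,\|\,\mu)\le K+\log N,\qquad D_{3^j}(\law x\,\|\,\mu)\le u_j+\log N\quad(j\ge1).
\end{equation}

We first estimate $F_v(z)$. For a fixed node $v$, apply Lemma \ref{mom} under $\mu$, conditionally on the coordinates from $t_v$ onwards. By \eqref{cond} and \eqref{gap}, the relevant sum is
\[
V_v=\sum_{i=\ell_v+1}^{\ell_v+t_v}r_i^2\le C+\frac{\log3}{2500}\,d .
\]
Use \eqref{select} with $\lambda=20$. The coefficient of $\bar d$ is $\frac{\log2}{10}+\frac{320\log3}{2500}<\frac14$, so \eqref{info} gives
\begin{equation}\label{Fz}
\E|F_v(z)|\le\tfrac1{20}K+\tfrac14\bar d+C .
\end{equation}

For $x$ we control relative entropy only on finite windows, so we truncate. For $k\ge1$, let $x^{(k)}$ consist of the first $3^km$ symbols of $x$ followed by $x^*$. The same argument gives
\begin{equation}\label{Fx}
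\E|F_v(x^{(1)})|\le\tfrac1{20}u_{p+1}+\tfrac14\bar d+C .
\end{equation}
With $t=t_v$, the increment
\[
F_v(x^{(k+1)})-F_v(x^{(k)})=\log\frac{\gamma_t(x_{[0,t)}\mid T^tx^{(k+1)})}{\gamma_t(x_{[0,t)}\mid T^tx^{(k)})}
\]
depends on the first $3^{p+k+1}$ coordinates. Its two boundary conditions agree with $T^tx$ in the first $3^km-t\ge3^{k-1}m$ places. Lemma \ref{mom} therefore applies with $V\le2m\,r_{3^{k-1}m}^2\le C3^{-k}$. Taking $\lambda=3^{k/2}\sqrt{1+\bar d+u_{p+k+1}}$ in \eqref{select}, we obtain
\begin{equation}\label{incr}
\E|F_v(x^{(k+1)})-F_v(x^{(k)})|\le C3^{-k/2}\sqrt{1+\bar d+u_{p+k+1}} .
\end{equation}

By continuity, $F_v(x^{(k)})\to F_v(x)$. Substituting \eqref{Fz}--\eqref{incr} in \eqref{K} gives
\begin{align*}
\tfrac{19}{20}K\le{}&\tfrac1{20}u_{p+1}+C+C\sum_{k\ge1}3^{-k/2}\sqrt{1+u_{p+k+1}}\\
&+\Big[C\sqrt{\bar d}+4\log(\bar d+2)-\big(\log2-\tfrac12\big)\bar d\,\Big].
\end{align*}
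The bracket is bounded above, because $\log2>1/2$. Since $u_p\le K$, Lemma \ref{rec} applies and proves the claim.

Next we show that $\mu_y$ is tail trivial for almost every $y$. Suppose not. By (G1) there is an $N\ge1$ such that, for $y$ in a set of positive measure, some $G'\in\G_y$ satisfies $G'\le N\mu_y$ and $\mu_y\not\ll G'$. These are Borel conditions on $(y,G')$. Choose such a $G'_y$ measurably on that set, and put $G'_y=\mu_y$ elsewhere. This contradicts the claim with $G_y=\mu_y$.

Finally, choose $G_y\in\G_y$ measurably, with $G_y\ne\mu_y$ wherever this is possible. The claim with $G'_y=\mu_y$ gives $G_y\ll\mu_y$, and (G2) gives $G_y=\mu_y$, almost everywhere. This proves (i).

By (i), any measurable choice $y\mapsto G_y\in\G_y$ is a version of $\mu_y$. The graph of $y\mapsto\G_y$ is compact, so such a choice is continuous at every $y$ for which $\G_y$ is a single point. This proves (ii).
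\end{proof}

\begin{corollary}\label{cor}
Suppose that $g$ satisfies \eqref{cond}, for instance that $\sum r_n^2<\infty$. Then the image of the $g$-measure under every homogeneous symbolic map is an almost $g$-measure.
\end{corollary}

\begin{proof}
Take the version of $\mu_y$ given by Theorem \ref{main}(ii). Since $\mu$ is invariant,
\[
\tilde g(\tilde ay)=\int\sum_{a:\,\pi a=\tilde a}g(ax)\,d\mu_y(x)
\]
defines a version of the induced $g$-function. It is continuous at $\tilde ay$ whenever $y\mapsto\mu_y$ is continuous at $y$. Such points have full measure, because $\tilde\mu$ is invariant.
\end{proof}

\subsection{A counterexample just above the square root}

\begin{theorem}\label{counter}
There are a $g$-function with $r_n=O((\log n)^3/\sqrt n)$ and a unique $g$-measure $\mu$, and a homogeneous symbolic map, such that every version of $\tilde g$ is discontinuous on a set of $\tilde\mu$-measure at least $1/2$.
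\end{theorem}

In this example the hidden symbols relay the instruction ``bias the output at time $t$'' from each scale to the next smaller one. A visible pattern can start the relay arbitrarily long before $t$. After that, the relay leaves no visible trace until time $t$.

\begin{proof}
\emph{The construction.} We describe $g$ as the transition rule of a process $(X_s)_{s\in\ZZ}$, with $x_j=X_{-j}$. A symbol is
\[
X_s=(\kappa_s,\zeta_s,\tau_s,w_s,o_s)\in\{-1,1\}^5,
\]
and $\pi$ deletes $w_s$. Given the past, the five coordinates are independent, and the first three are fair signs.

Let $k_0$ be large. For $k\ge k_0$ put
\[
m_k=10^k,\qquad\eps_k=k^3/\sqrt{m_k},\qquad I_k(t)=[t-2m_k,t-m_k).
\]
By Kraft's inequality there is a prefix-free family of words $c_k$ of lengths $\lceil2\log_2k\rceil$. The time $s$ has \emph{level} $k$ if $\kappa_{s-1}\kappa_{s-2}\cdots$ begins with $c_k$. This has probability $p_k\ge1/(2k^2)$. We write $\sum^{(k)}$ for a sum restricted to times of level $k$. Call $t$ a \emph{$k$-target} if at least one of the following holds:
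\begin{itemize}
\item[(T1)] $\sum^{(k)}_{s\in I_k(t)}w_s\zeta_{2s-t}\ge\frac12\eps_kp_km_k$;
\item[(T2)] on $I_k(t)$, the sequence $\tau$ is the word ${-}{+}\cdots{+}{-}$.
\end{itemize}
This depends only on the symbols in $[t-4m_k,t-m_k)$.

Suppose that $s$ has level $k$ and that exactly one $(k+1)$-target $t$ satisfies $s\in I_k(t)$. Then $w_s$ has conditional mean $\bar w_s=\eps_k\zeta_{2s-t}$. In all other cases $\bar w_s=0$. The output $o_t$ has conditional mean $1/2$ if $t$ is a $k_0$-target, and $0$ otherwise.

At a time $s$ of level $k$, the mean $\bar w_s$ depends only on the symbols in $[s-4m_{k+1},s)$. So if two pasts agree in their last $4m_k$ symbols, then the two values of $\bar w_s$ are either equal or both at most $\eps_k$ in modulus. Hence $r_n\le C\eps_k$ for $n>4m_k$, which gives the stated rate.

\medskip
\emph{The relay is reliable.} Call $(k,t)$ \emph{good} if (T2) fails and the following three conditions hold:
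\begin{itemize}
\item $I_k(t)$ contains at least $\frac34p_km_k$ times of level $k$;
\item $\big|\sum^{(k)}_{s\in I}\zeta_{2s-t}\zeta_{2s-t'}\big|\le\frac1{100}p_km_k$ for all intervals $I\subset I_k(t)$ and all $t'$ with $0<|t'-t|<m_k$;
\item $\big|\sum^{(k)}_{s\in I_k(t)}(w_s-\bar w_s)\zeta_{2s-t}\big|\le\frac1{10}\eps_kp_km_k$.
\end{itemize}
Apply the inequalities of McDiarmid, Hoeffding and Azuma, respectively. For the second condition, note that for fixed $t\ne t'$ the products are independent fair signs, independent of $\kappa$. For the third, note that $\eps_k^2p_k^2m_k\ge k^2/4$. We find that $(k,t)$ fails to be good with probability at most $\delta_k=Ce^{-ck^2}$, with absolute constants $c,C>0$.

Given a $(k+1)$-target $t'$, consider the times $s$ for which $t'$ is the only $(k+1)$-target with $s\in I_k(t')$. They form an interval. Call $t'$ \emph{active} if this interval is nonempty. Any three active targets span a distance greater than $m_k$, so at most four of them lie among $2m_k$ consecutive integers. Thus, when $(k,t)$ is good, the targets $t'\ne t$ contribute at most $\frac4{100}\eps_kp_km_k$ to $\sum^{(k)}_{s\in I_k(t)}\bar w_s\zeta_{2s-t}$. For good $(k,t)$ we conclude:
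\begin{itemize}
\item[(a)] if $t$ is a $k$-target, then it is an active $(k+1)$-target;
\item[(b)] if $t$ is the only $(k+1)$-target in $(t-m_k,t+m_k)$, then it is a $k$-target.
\end{itemize}

Let $\mu$ be any $g$-measure, extended to a two-sided stationary process, and let $q_k$ be the probability that $0$ is a $k$-target. By (a), both $q_k\le2/m_k+\delta_k$ and $q_k\le q_{k+1}+\delta_k$. Hence $q_k\le\sum_{j\ge k}\delta_j$. We choose $k_0$ so large that
\begin{equation}\label{small}
\sum_{k\ge k_0}3m_k\Big(2\delta_k+\sum_{j>k}\delta_j\Big)\le\delta:=\tfrac1{18}.
\end{equation}

\medskip
\emph{Uniqueness.} Fix $K>k_0$ and put $n=m_K/4$. For $k_0\le k\le K$ let
\[
\Lambda_k=\Big\{t:|t|\le n+2\sum_{k_0\le j<k}m_j\Big\}\subset[-m_K/2,m_K/2].
\]
From time $-2m_K$ onwards, generate $w_s$ and $o_s$ by means of independent uniform variables. These, together with $\kappa,\zeta,\tau$, are the \emph{driving variables}. For $k<K$ and $t\in\Lambda_k$, the definitions show:
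\begin{itemize}
\item[(c)] whether $t$ is a $k$-target is a fixed function of the driving variables after time $-m_K$ and of the $(k+1)$-targets in $(t-m_k,t+m_k)\subset\Lambda_{k+1}$.
\end{itemize}
Consider a fixed finite window. As $K\to\infty$, with probability tending to $1$ there is no $K$-target in $\Lambda_K$ and no time of level at least $K$ in the window. On this event, by (c), the symbols in the window are a fixed function of the driving variables. So $\mu$ is unique.

\medskip
\emph{Discontinuity.} Let $\mu'$ be $\mu$ conditioned on (T2) for the pair $(K,0)$. This is an event in the visible past. The conditioning fixes $\tau$ on $[-2m_K,-m_K)$ and leaves all other rules unchanged. Couple $\mu$ and $\mu'$ by giving them the same symbols before time $-2m_K$, and the same driving variables apart from that stretch of $\tau$.

By \eqref{small}, the following holds with probability at least $1-\delta$. For all $k_0\le k\le K$ and all $t\in\Lambda_k\cap[-m_k,m_k]$, the time $t$ is not a $(k+1)$-target of the $\mu$-process, and $(k,t)$ is good in both processes, except for $(K,0)$ in the $\mu'$-process. Here we use that (T2) cannot hold for both $(K,0)$ and $(K,t)$ when $0<|t|\le m_K/2$.

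On this event, we claim that for each $k_0\le k\le K$ the two processes have the same $k$-targets in $\Lambda_k\setminus\{0\}$, while $0$ is a $k$-target of the $\mu'$-process only. For $k=K$ this follows from (a), because the $(K+1)$-targets in $\Lambda_K$ are determined before time $-2m_K$. The step from $k+1$ to $k$ follows from (c) for $|t|\ge m_k$, and from (a) and (b) for $|t|<m_k$.

Taking $k=k_0$, we see that with probability at least $1-\delta$ the two processes show the same visible word $U$ on $[-n,0)$, while the conditional mean of $o_0$ given the full past is $0$ in one and $1/2$ in the other. Let $\phi(U),\phi'(U)\in[0,1/2]$ be the conditional means of $o_0$ given $U$ under $\mu$ and $\mu'$. Markov's inequality gives $\mu(\phi>1/8)\le4\delta$ and $\mu'(\phi'<3/8)\le4\delta$. Hence
\[
\mu(\phi'-\phi\ge1/4)\ge1-9\delta=1/2.
\]
Let $\psi$ be the conditional mean of $o_0$ given the whole visible past. Both $\phi(U)$ and $\phi'(U)$ are averages of $\psi$ over subsets of positive measure of the cylinder defined by $U$. So, with probability at least $1/2$, the essential oscillation of $\psi$ on this cylinder is at least $1/4$. These events decrease as $K\to\infty$, and every version of $\psi$ is discontinuous on their intersection. Since $\tilde g=(1+o_0\psi)/16$, the theorem follows.
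\end{proof}

\subsection{Berbee's condition is exact for continuity everywhere}

By \cite[Corollary 3]{JOP}, under \eqref{berbee} every $1$-block factor is a $g$-measure. For the converse, we replace the Ising model in the example of \cite{JOP} by a potential of Hofbauer's type \cite{hof}.

\begin{theorem}\label{exact}
Let $\rho_n\downarrow0$, and suppose that $\sum_ne^{-\rho_1-\dots-\rho_n}<\infty$. There are a $g$-function with $r_n\le\rho_n$ for all $n\ge2$, and a homogeneous symbolic map, such that $\tilde g$ has no continuous version, for any $g$-measure $\mu$.
\end{theorem}

\begin{proof}
Let $A=\{+,-,\tilde+,\tilde-,*\}$, and let $\pi$ merge $+$ and $-$ into a symbol $0$. Let $s(a)$ be the sign of $a$, with $s(*)=0$. If $x_0\in\{+,-\}$, let $N(x)\le\infty$ be the length of the initial run of symbols of $x$ with sign $s(x_0)$. Put $\varphi_1=M$, $\varphi_j=\rho_j$ for $j\ge2$, and $\varphi_\infty=0$. Choose $M>0$ so large that the numbers $w_j=e^{-\varphi_1-\dots-\varphi_j}$ have sum at most $1/10$. Define
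\[
g(x)=\tfrac18e^{-\varphi_{N(x)}}\quad\text{if }x_0=\pm,\qquad
g(x)=\tfrac18\big(1\pm\tfrac12s(x_1)\big)\quad\text{if }x_0=\tilde\pm,
\]
and give the remaining probability, which is at least $1/2$, to $*$. If $x$ and $x'$ agree in their first $n\ge2$ coordinates, then their runs have the same length or both have length at least $n$. It follows that $r_n\le\rho_n$ for $n\ge2$.

Suppose that the visible past begins with $n$ zeros followed by $n'$ symbols $\tilde+$. Up to a common factor, the hidden word consisting of $n$ pluses has weight at least $e^{-n\rho_{n'}}$. Any other hidden word is determined by the lengths $j_1,\dots,j_i$, with $i\ge1$, of its runs that are followed by a change of sign. Its weight is at most $w_{j_1}\cdots w_{j_i}$. These words have total weight at most $1/9$.

Thus, for large $n'$, the word of pluses has conditional probability at least $3/4$, whatever the more remote past. The next symbol is then $\tilde+$ with probability at least $5/32$. If the $n'$ symbols are $\tilde-$ instead, this probability is at most $3/32$. Since $n$ is arbitrary, no version of $\tilde g$ is continuous at $\tilde+000\cdots$.
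\end{proof}

\section{The long-range spin glass}

\subsection{The boundary energy}

Let $G_J$ and $G'_J$ be Gibbs measures that depend measurably on $J$. Sample $J$, and then $(\sigma,\sigma')$ from $G_J\otimes G'_J$. Put $\Lambda_m=S\cap[-m,m]$ and
\[
W_m(\sigma,\sigma')=\sum_{i\in\Lambda_m,\ j\notin\Lambda_m}J_{ij}\sigma_i\sigma'_j .
\]
For $m=3^p$, define
\[
u_p=\E\big[\,|W_m(\sigma,\sigma)|+|W_m(\sigma',\sigma')|+|W_m(\sigma,\sigma')|+|W_m(\sigma',\sigma)|\,\big].
\]

\begin{lemma}\label{energy}
The sequence $(u_p)$ is bounded.
\end{lemma}

\begin{proof}
Summing absolute values gives $u_p\le C3^{\theta p}$, with $\theta=\max(2-\alpha,1/2)<1$.

Let $\nu_M$ be the Gibbs measure on $\Lambda_M$ with free boundary condition. Given the spins outside $\Lambda_M$, the law of the spins inside has density $e^{\beta W_M}/\nu_M(e^{\beta W_M})$ with respect to $\nu_M$. The denominator is at least $1$, by Jensen's inequality and spin flip symmetry. Let $P_M$ be the joint law of $J$ and the restrictions of $\sigma,\sigma'$ to $\Lambda_M$. Let $Q_M$ be the corresponding law when the spins are sampled from $\nu_M\otimes\nu_M$. By convexity,
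\begin{equation}\label{sginfo}
D(P_M\|Q_M)\le\beta\,\E\big[W_M(\sigma,\sigma)+W_M(\sigma',\sigma')\big].
\end{equation}

Fix $m=3^p$ and write $W_m=\sum_{k\ge0}U_k$. Here $U_k$ is the sum over the set $E_k$ of pairs with $i\in\Lambda_m$ and $j\in\Lambda_{3^{k+1}m}\setminus\Lambda_{3^km}$. We have
\[
v_k:=\sum_{ij\in E_k}|i-j|^{-2\alpha}\le C3^{-k}.
\]
For $k=0$ this holds because $\sum_nn^{1-2\alpha}<\infty$. For $k\ge1$ there are at most $C3^km^2$ pairs, each at distance at least $\frac233^km$.

Fix $k$, put $M=3^{k+1}m$, and let $U$ be $U_k$ evaluated at any one of the four pairs in the definition of $u_p$. Let $\nu^\circ$ be the free measure on $\Lambda_M$ with the couplings in $E_k$ set to zero. It does not depend on those couplings. By Jensen's inequality,
\[
\frac{d\nu_M}{d\nu^\circ}(\sigma)\le\exp\Big(\beta\sum_{ij\in E_k}J_{ij}\big(\sigma_i\sigma_j-\nu^\circ(\sigma_i\sigma_j)\big)\Big).
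\]
Hence, for $\lambda\ge1$,
\[
\int e^{\pm\lambda U}dQ_M\le\E\int\exp\Big(\sum_{ij\in E_k}c_{ij}J_{ij}\Big)\,d(\nu^\circ\otimes\nu^\circ),
\]
where $|c_{ij}|\le\lambda+4\beta$ and the $c_{ij}$ do not depend on the couplings in $E_k$. Integrating over these couplings first, we get
\[
\int e^{\lambda|U|}dQ_M\le2e^{(\lambda+4\beta)^2v_k/2}\le2e^{C\lambda^23^{-k}}.
\]
Now \eqref{DV} and \eqref{sginfo} give
\[
\lambda\,\E|U|\le\beta u_{p+k+1}+\log2+C\lambda^23^{-k}.
\]
Take $\lambda=3^{k/2}\sqrt{1+u_{p+k+1}}$, and sum over $k$ and over the four pairs. The result is
\[
u_p\le C\sum_{k\ge0}3^{-k/2}\sqrt{1+u_{p+k+1}},
\]
and Lemma \ref{rec} applies.
\end{proof}

\subsection{Proof of Theorem \ref{glass}}

Suppose that uniqueness fails with positive probability. The set of pairs $(J,G)$ such that $G$ is a Gibbs measure for $J$ is Borel. By (G3) and measurable selection, we can choose Gibbs measures $G_J$ and $G'_J$ that are mutually singular with positive probability.

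Fix $J$ and $m=3^p$. Let $R=G_J\otimes G'_J$, and let $\hat R$ be its image under the map that exchanges $\sigma$ and $\sigma'$ on $\Lambda_m$. By the Gibbs property,
\[
\log\frac{dR}{d\hat R}=\beta\big(W_m(\sigma,\sigma)+W_m(\sigma',\sigma')-W_m(\sigma,\sigma')-W_m(\sigma',\sigma)\big).
\]
On $\Lambda_m$, the first configuration has law $G_J$ under $R$ and law $G'_J$ under $\hat R$. Therefore
\[
\E\,D\big(G_J|_{\Lambda_m}\,\big\|\,G'_J|_{\Lambda_m}\big)\le\E\,D(R\|\hat R)\le\beta u_p .
\]
By Lemma \ref{energy} and monotone convergence, $\E\,D(G_J\|G'_J)<\infty$. So $G_J\ll G'_J$ almost surely, which is a contradiction. \qed

\end{document}
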